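\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Eb{{\mathbb E}}
\newcommand\Cc{{\mathcal C}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Nc{{\mathcal N}}
\newcommand\Pc{{\mathcal P}}
\newcommand\Rc{{\mathcal R}}
\newcommand\Wc{{\mathcal W}}
\newcommand\eps{\epsilon}
\newcommand\tr{{\mathrm{tr}}}
\newcommand\im{\operatorname{Im}}
\newcommand\jb[1]{\langle #1\rangle}

\begin{document}

\title[Singular continuous spectrum of Vandermonde matrices]{Singular continuous spectrum and singular vectors of random Vandermonde matrices}
\author{Claude}
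\date{Autonomous unpublished manuscript}


\begin{abstract}
Random Vandermonde matrices with independent uniform nodes on the unit circle are considered, at any fixed aspect ratio.
Their local limit is a random operator on the Paley--Wiener space, obtained by sampling at the points of a Poisson process.
It is proved that, off its kernel, this operator almost surely has simple and purely singular continuous spectrum, which fills $[0,\infty)$.
The limiting eigenvalue distribution, in contrast, is equivalent to Lebesgue measure on $(0,\infty)$.
It follows that typical left singular vectors are neither localized nor extended.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_N$ be the $n\times N$ random Vandermonde matrix with entries $N^{-1/2}\zeta_i^j$, where the nodes $\zeta_1,\ldots,\zeta_n$ are independent and uniform on the unit circle, and $n/N\to\rho\in(0,\infty)$.
Ryan and Debbah~\cite{RD} found the limiting moments of $X_N^*X_N$, and Tucci and Whiting~\cite{TW11} showed that these determine a probability measure $\mu_\rho$ on $[0,\infty)$.
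They conjectured that there is an atom at $0$ and no other atom, but their later numerical work~\cite{TW14} suggests that the atom is absent in the square case.
For $n=N$, Boedihardjo and Dykema~\cite{BD} determined all the limiting $*$-moments of $X_N$, which are those of a $C[0,1]$-valued R-diagonal element.

These results leave open the nature of the singular vectors, and the spectral type of the operator behind the moments.
If $\zeta_j=e^{2\pi ix_j/N}$, then the entries of $X_NX_N^*$ are, up to phases, close to $\sin\pi(x_j-x_k)/\pi(x_j-x_k)$.
Thus, we have a one-dimensional disordered system whose hopping decays like the inverse of the distance.
In the physics literature this is the borderline between localized and extended states (see~\cite{Lev} and~\cite{MFDQS}).
For the related random Toeplitz matrices, Sen and Vir\'ag~\cite{SV13} conjectured that eigenvectors are localized on $N^{o(1)}$ Fourier modes, while the numerical work of Bogomolny and Giraud~\cite{BG} indicates that they are fractal.

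In this paper, we determine the spectral type of the Vandermonde model at all energies and all aspect ratios.
It is singular continuous.

The setting is the Paley--Wiener space $\Hc$ of functions in $L^2(\Reals)$ whose Fourier transforms are supported in $[-\pi,\pi]$.
Its reproducing kernels are the unit vectors
\[
k_x(y)=\frac{\sin\pi(y-x)}{\pi(y-x)},\qquad\langle f,k_x\rangle=f(x).
\]

\begin{defi}\label{def:H}
Let $\omega\subset\Reals$ be a Poisson process of intensity $\rho$.
The {\em limit operator} $H_\omega$ is the nonnegative self-adjoint operator on $\Hc$ associated with the closed form
\[
q_\omega(f)=\sum_{x\in\omega}|f(x)|^2,
\]
whose domain consists of all $f\in\Hc$ with $q_\omega(f)<\infty$.
We let $\Rc_\omega=(\ker H_\omega)^\perp$, which is the closed span of $\{k_x:x\in\omega\}$.
\end{defi}

Almost surely, the form domain contains the Schwartz functions in $\Hc$, so it is dense.
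The restriction of $H_\omega$ to $\Rc_\omega$ is unitarily equivalent to the nonzero part of the infinite Gram matrix $(k_x(y))_{x,y\in\omega}$.

To be precise, we prove the following for every $\rho>0$.
\begin{enumerate}
\item Almost surely, the restriction of $H_\omega$ to $\Rc_\omega$ has simple and purely singular continuous spectrum (Theorem~\ref{thm:main}).
\item The measure $\mu_\rho$ has mass $\max(1-\rho,0)$ at $0$. On $(0,\infty)$ it has a density $p$ with $0<p(E)\le(1+\rho)/E$ almost everywhere (Theorem~\ref{thm:law}).
\item All but $o(N)$ of the left singular vectors $u$ of $X_N$ with nonzero singular value satisfy
\[
\|u\|_\infty=o(1)\qquad\text{and}\qquad\|u\|_1=o(\sqrt N).
\]
Thus, they spread over an unbounded number, but a vanishing proportion, of the nodes (Theorem~\ref{thm:vectors}).
\end{enumerate}
Our arguments give no rate in the third statement.

The nearest rigorous results known to us concern lattice operators with random coefficients.
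Localization for one-dimensional models with power-law hopping is proved in~\cite{JM} and~\cite{JS}.
Ammari and Qiu~\cite{AQ} exclude absolutely continuous spectrum for a class of operators with critical long-range hopping, and leave open whether the spectrum is pure point or singular continuous.
In our model, the only randomness is in the positions of the nodes.
There is no coupling constant over which to average, so neither the Simon--Wolff theorem~\cite{SW} nor the averaging used in~\cite{SV11} for the Toeplitz limit law applies.

We do borrow several ideas.
The special form of resolvents of sine kernel operators goes back to~\cite{IIKS}, and the principle that absolutely continuous spectrum forces ballistic spreading to~\cite{Gua}.
Our proof of simplicity is modelled on that of Jak\v si\'c and Last~\cite{JL}.
Our averaging formula is an instance of that of Birman and Solomyak~\cite{BS}.
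Counting resonances in order to exclude eigenvalues is in the spirit of Aizenman and Warzel~\cite{AW}.
The main new work is in Section~\ref{sec:sc}, where we show that inserting a distant node would destroy any square integrable eigenfunction.

\smallskip\noindent
{\bf Contents:}
In Section~\ref{sec:limit}, we describe the Green's function of $H_\omega$ and prove that $H_\omega$ is the local limit of $X_N^*X_N$.
In Section~\ref{sec:ac}, we exclude absolutely continuous spectrum.
In Section~\ref{sec:cyclic}, we find cyclic vectors and average over the position of one node.
In Section~\ref{sec:sc}, we exclude eigenvalues and prove the main result.
In Section~\ref{sec:finite}, we treat $\mu_\rho$ and the singular vectors of $X_N$.

\smallskip\noindent
{\bf Notation:}
We write $\omega\cup x$ for $\omega\cup\{x\}$, and $\sigma_{\omega,x}$ for the spectral measure of $H_\omega$ at $k_x$.
We let $\dot k_x=\partial_xk_x$, so that $\langle f,\dot k_x\rangle=f'(x)$.
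Differentiation is a skew-adjoint operator on $\Hc$ of norm $\pi$.
We put $\jb x=(1+x^2)^{1/2}$ and $a\wedge b=a_1b_2-a_2b_1$ for $a,b\in\Cpx^2$.
The random variable $U_L$ is uniform on $[-L,L]$ and independent of $\omega$.
The normalized trace on matrices is $\tr$.

\section{The limit operator and its Green's function}
\label{sec:limit}

In this section, we collect the basic properties of $H_\omega$ and relate it to the matrices $X_N$ (see Proposition~\ref{prop:limit}).

The Poisson process is ergodic under translations, and it satisfies the Mecke formula~\cite{LP}: for nonnegative measurable $\Phi$,
\begin{equation}\label{eq:Mecke}
\Eb\sum_{x\in\omega}\Phi(\omega,x)=\rho\int_\Reals\Eb\,\Phi(\omega\cup x,x)\,dx.
\end{equation}
Hence an almost sure property of $\omega$ holds for $\omega\cup x$, for almost every $(\omega,x)$.
Conversely, a property of $(\omega\cup x,x)$ that holds for almost every $(\omega,x)$ holds almost surely for all pairs $(\omega,x)$ with $x\in\omega$.

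\begin{lemma}\label{lem:influence}
Let $\Phi$ be a measurable function of $\omega$ with values in a separable metric space.
Then $\Phi(\omega\cup U_L)\to\Phi(\omega)$ in probability as $L\to\infty$.
\end{lemma}
\begin{proof}
By~\eqref{eq:Mecke}, the law of $\omega\cup U_L$ has density $\#(\omega\cap[-L,L])/(2\rho L)$ with respect to the law of $\omega$.
This density tends to $1$ in $L^1$.
We may therefore replace $\Phi$ by an approximation in probability that depends only on $\omega\cap[-R,R]$ for some $R$, and then the claim is clear.
\end{proof}

For $z\notin[0,\infty)$, let
\[
G_\omega(x,y;z)=\langle(H_\omega-z)^{-1}k_y,k_x\rangle,\qquad g_\omega(x;z)=G_\omega(x,x;z).
\]
We omit $\omega$ and $z$ when they are understood.
The kernel $G$ is symmetric, since $H_\omega$ commutes with complex conjugation.
Since $H_{\omega\cup u}=H_\omega+\langle\cdot,k_u\rangle k_u$, we have
\begin{equation}\label{eq:rankone}
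G_{\omega\cup u}(x,y)=G(x,y)-\frac{G(x,u)G(u,y)}{1+g(u)}.
\end{equation}
By monotone convergence of forms~\cite[Theorem S.14]{RS}, $H_{\omega\cap[-R,R]}\to H_\omega$ in the strong resolvent sense as $R\to\infty$.

\begin{lemma}\label{lem:wedge}
Let $G$ be one of the kernels $G_\omega(\cdot,\cdot;z)$, or a pointwise limit of them.
Then there is $F:\Reals\to\Cpx^2$ such that
\begin{equation}\label{eq:wedge}
B(x,y):=(x-y)G(x,y)=F(x)\wedge F(y).
\end{equation}
If $B(a,b)\ne0$, then we may take $F=\big(B(a,\cdot),B(b,\cdot)/B(a,b)\big)$.
\end{lemma}
\begin{proof}
For $\omega=\emptyset$, take a multiple of $(\sin\pi x,\cos\pi x)$.
Suppose~\eqref{eq:wedge} holds and let $\tilde F(x)=F(x)-cG(x,u)F(u)$, where $c$ is a constant.
Then
\[
\tilde F(x)\wedge\tilde F(y)=(x-y)G(x,y)-cG(x,u)G(u,y)\big((x-u)+(u-y)\big).
\]
By~\eqref{eq:rankone} and induction, \eqref{eq:wedge} holds for finite $\omega$.
It implies the Pl\"ucker relation
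\[
B(a,b)B(x,y)=B(a,x)B(b,y)-B(a,y)B(b,x).
\]
This relation passes to pointwise limits, and it gives back~\eqref{eq:wedge} with the stated $F$.
\end{proof}

The map $W:\Hc\to L^2(\Reals)$ given by $Wf(x)=f(x)/\jb x$ is injective and Hilbert--Schmidt.
We call $(\omega,E)$ {\em regular} if $W(H_\omega-E-i\eta)^{-1}W^*$ converges in Hilbert--Schmidt norm as $\eta\downarrow0$.
By the theorem of Birman and \`Entina (see~\cite[\S6.1]{Yaf}), for any self-adjoint operator and any Hilbert--Schmidt $W$, this convergence holds for almost every $E$.
Regularity is invariant under translations of $\omega$, and it implies that $E$ is not an eigenvalue of $H_\omega$.

\begin{lemma}\label{lem:boundary}
Let $(\omega,E)$ be regular.
Then $G(x,y;E+i\eta)$ converges locally uniformly, as $\eta\downarrow0$, to an entire function $G(x,y;E)$.
For real $x$, the function $G(\cdot,x;E)$ has exponential type at most $\pi$, and $G(\cdot,x;E)/\jb\cdot\in L^2(\Reals)$.
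For real $x,y$ and $0\le\eta\le1$, we have $|G(x,y;E+i\eta)|\le C_{\omega,E}\jb x\jb y$.
\end{lemma}
\begin{proof}
If $f\in\Hc$, then $e^{\pm i\pi w}f(w)/(w\pm i)$ lies in the Hardy space of the upper, respectively lower, half-plane, and has norm $\|Wf\|$.
Applying the mean value inequality on the unit disk centered at $w$, we get
\[
|f(w)|\le C(1+|w|)e^{\pi|\im w|}\|Wf\|\qquad(w\in\Cpx).
\]
Thus $f(w)=\langle Wf,h_w\rangle$ for some $h_w$ whose norm is at most $C(1+|w|)e^{\pi|\im w|}$.
Applying this in both variables of $G$ gives all the assertions.
\end{proof}

Formula~\eqref{eq:rankone} remains valid for these boundary values whenever $1+g(u)\ne0$.

\begin{lemma}\label{lem:sumrule}
For $s>0$, we have $s\,\Eb g_\omega(0;-s)+\rho\,\Eb g_{\omega\cup0}(0;-s)=1$.
\end{lemma}
\begin{proof}
Let $f=(H_\omega+s)^{-1}k_0$.
We have $q_\omega(f)\le1/s$ and $\Eb q_\omega(k_0)=\rho$.
Therefore,
\[
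1=\langle k_0,k_0\rangle=sf(0)+\sum_{x\in\omega}G(x,0)k_0(x),
\]
and the sum is absolutely integrable.
By~\eqref{eq:Mecke}, stationarity and the reproducing property, its expectation is
$\rho\,\Eb\int G_{\omega\cup0}(0,-x)k_0(x)\,dx=\rho\,\Eb g_{\omega\cup0}(0)$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\mu^{(N)}$ be the empirical eigenvalue distribution of $X_N^*X_N$, and let $\sigma^{(N)}_i$ be the spectral measure of $X_N^*X_N$ at the unit vector $X_N^*e_i$.
Then, for the weak topology, $\mu^{(N)}$ converges in probability to $\mu_\rho=\Eb\sigma_{\omega,0}$, and $\sigma^{(N)}_1$ converges in distribution to $\sigma_{\omega\cup0,0}$.
\end{prop}
\begin{proof}
Write $\zeta_l=e^{2\pi ix_l/N}$ with $x_l\in[-N/2,N/2)$.
Let $\kappa_x\in\Cpx^N$ have coordinates $N^{-1/2}\exp(-2\pi ix(j-\frac{N+1}2)/N)$.
Then $X_N^*X_N=\sum_l\kappa_{x_l}\kappa_{x_l}^*$, and $\langle\kappa_x,\kappa_y\rangle\to\langle k_x,k_y\rangle$ locally uniformly.
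For $s>0$, let $a_N=\langle(X_N^*X_N+s)^{-1}\kappa_0,\kappa_0\rangle$, and let $b_N$ be the same quantity with $x_1$ set equal to $0$.
By rotation invariance, $\Eb a_N=\Eb\,\tr(X_N^*X_N+s)^{-1}$, and $b_N$ is distributed as $\int(\lambda+s)^{-1}d\sigma_1^{(N)}$, jointly in $s$.
Taking the trace of $(X_N^*X_N+s)(X_N^*X_N+s)^{-1}$, we find
\begin{equation}\label{eq:finitesum}
s\,\Eb a_N+\frac nN\,\Eb b_N=1.
\end{equation}

Define $a_{N,R}$ and $b_{N,R}$ in the same way, keeping only the terms with $|x_l|\le R$.
Then $a_N\le a_{N,R}\le1/s$ and $b_N\le b_{N,R}\le1/s$.
The truncated quantities are continuous functions of finite Gram matrices.
As $N\to\infty$, they therefore converge in distribution, jointly in $s$, to $g_{\omega\cap[-R,R]}(0;-s)$ and $g_{(\omega\cap[-R,R])\cup0}(0;-s)$.
Letting $R\to\infty$, we obtain
\[
\limsup\Eb a_N\le\Eb g_\omega(0;-s),\qquad\limsup\Eb b_N\le\Eb g_{\omega\cup0}(0;-s).
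\]
Comparing~\eqref{eq:finitesum} with Lemma~\ref{lem:sumrule}, we see that both sequences converge to these upper bounds.
In particular, $\lim_R\lim_N\Eb|b_{N,R}-b_N|=0$, which gives the convergence of $\sigma_1^{(N)}$.
Finally, changing one node changes $\tr(X_N^*X_N+s)^{-1}$ by at most $2/(Ns)$.
By the Efron--Stein inequality its variance is $O(1/N)$, and the convergence of $\mu^{(N)}$ follows.
\end{proof}

\section{Absence of absolutely continuous spectrum}
\label{sec:ac}

In this section, we prove the first half of the main result.

\begin{prop}\label{prop:noac}
Almost surely, $H_\omega$ has no absolutely continuous spectrum.
\end{prop}

We begin with a bound expressing that propagation is at most ballistic.

\begin{lemma}\label{lem:ballistic}
For all $E\in\Reals$ and $\eta,R>0$,
\[
\Eb\int_{|y|>R}|G(0,y;E+i\eta)|^2\,dy\le\frac{32}{\eta^2R}.
\]
\end{lemma}
\begin{proof}
The operator on $L^2[-L,L]$ with kernel $G$ has norm at most $1/\eta$.
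Its commutator with multiplication by $x$ has norm at most $2L/\eta$ and, by Lemma~\ref{lem:wedge}, rank at most $2$.
So the square of the Hilbert--Schmidt norm of the commutator is at most $8L^2/\eta^2$.
Taking expectations and using stationarity, we get
\[
L\int_{|y|\le L}y^2\,\Eb|G(0,y)|^2\,dy\le8L^2/\eta^2.
\]
Hence the region $L/2<|y|\le L$ contributes at most $32/(\eta^2L)$ to the integral in the statement.
Now sum over $L=2R,4R,\ldots$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noac}]
Let $D_\eta=\eta((H_\omega-E)^2+\eta^2)^{-1}$, whose kernel is $\im G(x,y;E+i\eta)$.
Write $D_\eta=D^a_\eta+D^s_\eta$ according to the absolutely continuous and singular subspaces of $H_\omega$.
Both terms are nonnegative operators, so their kernels satisfy $D(x,y)^2\le D(x,x)D(y,y)$.
Let $p_\omega$ be the density of the absolutely continuous part of $\sigma_{\omega,0}$.

By the theorems of Fatou, Lebesgue and Fubini, almost every $E$ has the following properties as $\eta\downarrow0$.
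Almost surely, $(\omega,E)$ is regular and
\[
D^a_\eta(0,0)\to\pi p_\omega(E),\qquad D^s_\eta(0,0)\to0,\qquad\frac{\sigma_{\omega,0}([E-\eta,E+\eta])}{2\eta}\to p_\omega(E).
\]
Also, $\Eb D^a_\eta(0,0)\to\pi\Eb p_\omega(E)<\infty$, and $\Eb D^s_\eta(0,0)$ stays bounded.
Fix such an $E$, and let $\eta\downarrow0$ along a sequence.
By Scheff\'e's lemma, the variables $D^a_\eta(0,0)$ are uniformly integrable.

Fix $A\ge1$ and put $U=U_{A/\eta}$.
By~\eqref{eq:rankone}, at $z=E+i\eta$ we have
\[
G(0,U)^2=(1+g(U))\big(g_\omega(0)-g_{\omega\cup U}(0)\big).
\]
The first factor is tight, by stationarity and regularity.
The second tends to $0$ in probability, by Lemma~\ref{lem:influence} applied to the function $\eta\mapsto g_\omega(0;E+i\eta)$, regarded as an element of $C[0,1]$.
Thus $D_\eta(0,U)\to0$ in probability.

Let $\Eb_U$ denote integration over $U$ alone.
We have
\[
\Eb_UD^s_\eta(0,U)^2\le D^s_\eta(0,0)\,\Eb_UD^s_\eta(U,U)\to0
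\]
in probability, because the last factor has bounded mean.
Hence $D^s_\eta(0,U)$, and so also $D^a_\eta(0,U)$, tends to $0$ in probability.
On the event $D^a_\eta(0,0)\le M$, the variable $D^a_\eta(0,U)^2$ is dominated by the uniformly integrable variable $MD^a_\eta(U,U)$.
Since $M$ is arbitrary, $\Eb_UD^a_\eta(0,U)^2\to0$ in probability.
We conclude that
\[
\eta\int_{|y|\le A/\eta}D_\eta(0,y)^2\,dy=2A\,\Eb_UD_\eta(0,U)^2\to0
\]
in probability.
By Lemma~\ref{lem:ballistic}, the corresponding integral over $|y|>A/\eta$ has mean at most $32/A$.
Since $A$ is arbitrary, $\eta\|D_\eta k_0\|^2\to0$ in probability.
However,
\[
\eta\|D_\eta k_0\|^2=\int\frac{\eta^3\,d\sigma_{\omega,0}(\lambda)}{((\lambda-E)^2+\eta^2)^2}\ge\frac{\sigma_{\omega,0}([E-\eta,E+\eta])}{4\eta}\to\frac{p_\omega(E)}2.
\]
So $p_\omega(E)=0$ almost surely, and $\sigma_{\omega,0}$ is almost surely singular.
By stationarity, the same holds for $\sigma_{\omega,x}$ for all rational $x$, and these $k_x$ span a dense subspace.
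\end{proof}

\begin{defi}
An energy $E>0$ is {\em typical} if, almost surely, $(\omega,E)$ is regular, the kernel $G(x,y;E)$ is real on $\Reals^2$, and $g(0;E)\ne-1$.
\end{defi}

Almost every $E>0$ is typical.
Indeed, by Proposition~\ref{prop:noac}, for almost every $(\omega,E)$ the nonnegative kernel $\im G$ vanishes at the rational points of the diagonal, hence everywhere.
Moreover, a nonconstant Herglotz function takes the boundary value $-1$ only on a null set.

\section{Cyclic vectors and averaging over the position of a node}
\label{sec:cyclic}

In this section, we prove three lemmas that take the place of the usual averaging over coupling constants.
We use the following facts about a rank one perturbation $H+\langle\cdot,k\rangle k$ (see~\cite[Chapters 11 and 12]{Sim}).
The cyclic subspace of $k$ is the same for both operators, and the operators agree on its orthogonal complement.
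The singular parts of the two spectral measures at $k$ are mutually singular.

\begin{lemma}\label{lem:cyclic}
Almost surely, for every $x\in\omega$, the vector $k_x$ is cyclic for the restriction of $H_\omega$ to $\Rc_\omega$.
\end{lemma}
\begin{proof}
Fix $\omega$, and choose $f\in\Hc$ whose spectral measure $m$ dominates all the spectral measures of $H_\omega$.
We first show that $\sigma_{\omega,x}$ is equivalent to $m$ for almost every $x$.
Let $V:L^2(m)\to\Hc$ be the isometry $\varphi\mapsto\varphi(H_\omega)f$.
We have $k_x=\sum_jx^jk^{(j)}/j!$ with $\|k^{(j)}\|\le\pi^j$.
So, for $m$-almost every $E$, the function
\[
h_E(x)=\sum_jx^j(V^*k^{(j)})(E)/j!
\]
is entire, and for each $x$ it represents $V^*k_x$.
If $h_E\equiv0$ for $E$ in a set $S$, then $1_S(H_\omega)f$ is orthogonal to every $k_x$, so $m(S)=0$.
Thus $h_E$ has countably many zeros for $m$-almost every $E$.
Since $d\sigma_{\omega,x}(E)\ge|h_E(x)|^2dm(E)$, the claim follows from Fubini's theorem.

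Let $\Cc$ be the cyclic subspace of $k_x$.
For almost every $(\omega,x)$, Proposition~\ref{prop:noac} shows that $\sigma_{\omega,x}$ and $\sigma_{\omega\cup x,x}$ are singular measures, hence mutually singular.
So there is a Borel set $S$ that carries $\sigma_{\omega\cup x,x}$ and has $m(S)=0$.
Since $H_{\omega\cup x}=H_\omega$ on $\Cc^\perp$, the projection onto $\Cc$ is $1_S(H_{\omega\cup x})$.
By~\eqref{eq:Mecke}, almost surely, the cyclic subspace of every $k_x$ with $x\in\omega$ is a spectral subspace of $H_\omega$.
These countably many subspaces span $\Rc_\omega$.
Hence $\Rc_\omega$ is an orthogonal sum of cyclic spectral subspaces belonging to disjoint sets, and $H_\omega$ has multiplicity one on $\Rc_\omega$.

By the first paragraph, for almost every $x$, the vector $1_{(0,\infty)}(H_\omega)k_x$ is therefore cyclic for $H_\omega$ on $\Rc_\omega$.
So $\Cc$ contains $\Rc_\omega$ and $k_x$, and $\Cc=\Rc_{\omega\cup x}$.
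Another use of~\eqref{eq:Mecke} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:flat}
Almost surely, the following holds.
If a closed subspace $V\subseteq\Rc_\omega$ reduces $H_\omega$, and $f'(x)=0$ for all $f\in V$ and $x\in\omega$, then $V=\{0\}$.
\end{lemma}
\begin{proof}
Let $\Wc_\omega=\{f\in\Rc_\omega:f'\perp\Rc_\omega\}$, so that the hypothesis says $V\subseteq\Wc_\omega$.
By ergodicity, we may assume that $\Wc_\omega\ne\{0\}$ almost surely.
Take $0\ne f\in\Wc_\omega$.
For almost every $x$, we have $f'(x)\ne0$ and, consequently, $k_x\notin\Rc_\omega$.
Let $h\in\Wc_{\omega\cup x}$ and write $h=h_0+ck_x$ with $h_0\in\Rc_\omega$.
Then
\[
0=\langle h',f\rangle=-\langle h,f'\rangle=-c\,\overline{f'(x)},
\]
so $c=0$.
This shows $\Wc_{\omega\cup x}\subseteq\Rc_\omega$.

Suppose $V\subseteq\Wc_{\omega\cup x}$ reduces $H_{\omega\cup x}$.
For $h\in V$ in the domain of this operator,
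\[
h(x)k_x=H_{\omega\cup x}h-H_\omega h\in\Rc_\omega,
\]
so $h(x)=0$.
Hence $V\perp k_x$, and $V=\{0\}$ by Lemma~\ref{lem:cyclic}.
The assertion thus holds for $\omega\cup x$ for almost every $(\omega,x)$, and so almost surely.
\end{proof}

For fixed $\omega$, define signed measures and functions by
\[
\nu_x(S)=2\langle1_S(H_{\omega\cup x})k_x,\dot k_x\rangle,\qquad\xi_x(E)=\tfrac1\pi\arg(1+g_\omega(x;E+i0)).
\]
Here $\xi_x$ is the spectral shift function.
It is integrable, it takes values in $[0,1]$, and $\log(1+g(x;z))=\int\xi_x(\lambda)(\lambda-z)^{-1}d\lambda$ (see~\cite[Chapter 11]{Sim}).

\begin{lemma}\label{lem:average}
For $a<b$ and every Borel set $S$,
\[
\int_a^b\nu_x(S)\,dx=\int_S(\xi_b-\xi_a)\,dE.
\]
In particular, if $S$ is Lebesgue null, then, for almost every $x$, the measure $\nu_x$ vanishes on all Borel subsets of $S$.
\end{lemma}
\begin{proof}
By~\eqref{eq:rankone}, $G_{\omega\cup x}(y,x)=G(y,x)/(1+g(x))$.
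Differentiating in $y$ at $y=x$, we get
\[
\int\frac{d\nu_x(\lambda)}{\lambda-z}=\frac{2\partial_1G(x,x;z)}{1+g(x;z)}=\partial_x\log(1+g(x;z)).
\]
Integrate over $[a,b]$ and use the uniqueness of Stieltjes transforms.
For the last assertion, apply the formula to the sets $S\cap(-\infty,t]$ with $t$ rational, for all $a<b$.
\end{proof}

\section{Singular continuous spectrum}
\label{sec:sc}

In this section, we prove the main theorem (Theorem~\ref{thm:main}).
The remaining ingredient is a statement at a fixed energy.
When $(\omega,E)$ is regular and the boundary kernel is real, let
\[
\Nc(\omega,E)=\{x\in\Reals:1+g(x)=0,\ g'(x)\ne0,\ G(\cdot,x)\in L^2(\Reals)\}.
\]
As we will see, this set contains the positions at which a new node creates an eigenfunction of energy $E$ whose derivative at that node is nonzero.

\begin{prop}\label{prop:noroots}
If $E$ is typical, then $\Nc(\omega,E)$ is almost surely empty.
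\end{prop}

We argue by contradiction.
Until the proposition is proved, we fix a typical $E$ and assume that $\Nc=\Nc(\omega,E)$ is nonempty with positive probability.
By ergodicity, $\Nc$ is then almost surely a nonempty discrete set, and by stationarity it is unbounded in both directions.

By Lemmas~\ref{lem:wedge} and~\ref{lem:boundary}, we can choose $F$ in~\eqref{eq:wedge}, measurably in $\omega$, to be real and entire with $F/\jb\cdot^2\in L^2$.
It is unique up to the action of $SL_2(\Reals)$.
Since $g=F'\wedge F$, we have $F(x)\ne0$ for $x\in\Nc$.
Consider the subspace
\[
\Lc=\{w\in\Reals^2:(F\wedge w)/\jb\cdot\in L^2(\Reals)\}.
\]
As $|y|\to\infty$, we have $G(y,x)=F(y)\wedge F(x)/y+O(|F(y)|/y^2)$.
Hence, for finite real linear combinations,
\begin{equation}\label{eq:L2}
\sum_jc_jG(\cdot,x_j)\in L^2(\Reals)\quad\Longleftrightarrow\quad\sum_jc_jF(x_j)\in\Lc.
\end{equation}
In particular, $\Lc\ne\{0\}$.
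The dimension of $\Lc$ is invariant under translations, so it is almost surely constant.

\begin{lemma}\label{lem:dim1}
The dimension of $\Lc$ is not $1$.
\end{lemma}
\begin{proof}
Suppose it is.
We may take $F=(\chi,\phi)$ and $\Lc=\Reals\times\{0\}$.
By~\eqref{eq:L2}, $\phi$ vanishes on $\Nc$.
Let $x_0(\omega)$ be the least positive element of $\Nc(\omega,E)$.
Since it is a simple zero of $1+g$, the meromorphic function
\[
c(y)=y-\frac{\chi(y)\phi(y)}{1+g(y)}
\]
is analytic at $x_0(\omega)$.

Put $u=U_L$ and $x=x_0(\omega\cup u)$.
The symbols $G,g,\chi,\phi,c$ continue to refer to $\omega$.
Almost surely, $\phi(u)\ne0$ and $1+g(u)\ne0$.
Let $r=G(x,u)/(1+g(u))$, so that $G_{\omega\cup u}(\cdot,x)=G(\cdot,x)-rG(\cdot,u)$.
Since $x\in\Nc(\omega\cup u,E)$, formulas~\eqref{eq:rankone} and~\eqref{eq:L2} give
\begin{equation}\label{eq:two}
1+g(x)=r^2(1+g(u)),\qquad\phi(x)=r\phi(u).
\end{equation}
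If $r=0$, then $\phi(x)=0$ and $\chi(x)\phi(u)=(x-u)G(x,u)=0$.
This gives $F(x)=0$, contradicting $g(x)=-1$.
So $r\ne0$, and~\eqref{eq:wedge} reads
\[
(x-u)\,r\,(1+g(u))=\frac{\chi(x)\phi(x)}r-r\chi(u)\phi(u).
\]
Dividing by $r(1+g(u))$ and using~\eqref{eq:two}, we get $c(u)=c(x)$.

By Lemma~\ref{lem:influence}, $x\to x_0(\omega)$ in probability as $L\to\infty$.
Thus $c(u)$ is tight, and
\begin{equation}\label{eq:ratio}
\frac{\chi(u)\phi(u)}{u(1+g(u))}=1-\frac{c(u)}u\to1\quad\text{in probability}.
\end{equation}
Fix $s\in\Reals$.
The same limit holds for $u'=u+s$, since the total variation distance between the laws of $u$ and $u'$ tends to $0$.
The real numbers $\chi(u)\phi(u')$ and $\phi(u)\chi(u')$ differ by $sG(u,u')$, up to sign.
Their product therefore satisfies
\[
\chi(u)\phi(u)\,\chi(u')\phi(u')\ge-\tfrac14s^2G(u,u')^2.
\]
Divide by $uu'$ and use~\eqref{eq:ratio}.
The laws of $G(u,u')$ and of $(1+g(u))(1+g(u'))$ do not depend on $L$, so we conclude that $(1+g(0))(1+g(s))\ge0$ almost surely.
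By stationarity and continuity, $1+g$ almost surely does not change sign.
This contradicts the existence of a simple zero.
\end{proof}

We may now assume $\Lc=\Reals^2$.
Then $\gamma(x)=\int G(x,y)^2dy$ is finite and, by~\eqref{eq:wedge} and dominated convergence, continuous in $x$.
By the Paley--Wiener theorem, $G(x,\cdot)\in\Hc$.
For $A\ge1$, let $\Nc_A$ be the set of $v\in\Nc$ such that
\begin{enumerate}
\item[(i)] $\gamma\le A$ on $[v-1,v+1]$, and $\omega$ has at most $A$ points in $[v-2,v+2]$,
\item[(ii)] $|t|/A\le|1+g(v+t)|\le A|t|$ whenever $|t|\le1/A$.
\end{enumerate}
These sets increase to $\Nc$ as $A\to\infty$, and distinct points of $\Nc_A$ are more than $1/A$ apart.
The next lemma shows that square summability of $G$ forces summability along $\Nc_A$.

\begin{lemma}\label{lem:ell1}
There is a constant $C_A$ such that, for every $x\in\Reals$,
\[
\Eb\Big(1_{\{\gamma(x)\le A\}}\sum_{v\in\Nc_A}|G(x,v)|\Big)\le C_A.
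\]
\end{lemma}
\begin{proof}
By stationarity, we may take $x=0$.
Let $M=25A^4$.
Call $u\in\omega$ {\em resonant} if $\|G_\omega(0,\cdot)\|\le M$, $|G_\omega(0,u)|\ge1$ and $\omega$ has at most $A+1$ points in $[u-1,u+1]$.
Every $h\in\Hc$ satisfies
\[
\sum_{j\in\mathbf Z}\sup_{[j,j+1]}|h|^2\le\|h\|^2+2\|h\|\,\|h'\|\le(1+2\pi)\|h\|^2.
\]
Thus, there are never more than $(1+2\pi)M^2(A+1)$ resonant points.

Suppose $\gamma(0)\le A$ and let $f=G(0,\cdot)$, so that $|f|\le\sqrt A$ and $|f'|\le\pi\sqrt A$.
Put $\delta=1/(8A^2)$.
For $v\in\Nc_A$ with $b=|f(v)|>0$, let $J_v=[v+\delta b/2,\,v+\delta b]$.
These intervals are disjoint, since $\delta b<1/A$.
For $u\in J_v$, we have
\[
\frac b2\le|f(u)|\le\frac{3b}2,\qquad\frac{\delta b}{2A}\le|1+g(u)|\le A\delta b.
\]
So $r=f(u)/(1+g(u))$ satisfies $1\le|r|\le24A^3$.
By~\eqref{eq:rankone}, we have $G_{\omega\cup u}(0,u)=r$ and
\[
\|G_{\omega\cup u}(0,\cdot)\|=\|f-rG(u,\cdot)\|\le(1+|r|)\sqrt A\le M.
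\]
Hence $u$ is resonant in $\omega\cup u$.
By~\eqref{eq:Mecke}, the expected number of resonant points is at least $\rho\delta/2$ times the expectation in the statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noroots}]
We will contradict Lemma~\ref{lem:ell1}.
Let $\Pc\subseteq\Nc_A$ be a set that is defined covariantly under translations and is nonempty with positive probability.
By the ergodic theorem, it almost surely has positive density, so that
\begin{equation}\label{eq:harmonic}
\sum_{v\in\Pc}\frac1{\jb v}=\infty.
\end{equation}

\smallskip\noindent
{\em Case 1: with positive probability, $F(v)\wedge F(v')\ne0$ for some $v,v'\in\Nc$.}
Let $\Pc$ be the set of $v\in\Nc_A$ for which there is $v'\in\Nc_A$ with $|v-v'|\le A$ and $|F(v)\wedge F(v')|\ge1/A$.
For $A$ large, \eqref{eq:harmonic} holds.
For each such pair, one of $|F(v)|$ and $|F(v')|$ is at least $A^{-1/2}$, and each point belongs to a bounded number of pairs.
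Therefore,
\[
\sum_{v\in\Nc_A}\frac{|F(v)|}{\jb v}=\infty.
\]
On the other hand, Lemma~\ref{lem:ell1}, applied with all integers larger than $A$, shows that almost surely $\sum_{v\in\Nc_A}|G(x,v)|<\infty$ for all rational $x$.
Taking two rational points at which the values of $F$ are linearly independent and using~\eqref{eq:wedge}, we get a contradiction.

\smallskip\noindent
{\em Case 2: almost surely, the vectors $F(v)$, $v\in\Nc$, are parallel.}
For $v,w\in\Nc$, write $F(v)=t_{vw}F(w)$.
The numbers $t_{vw}$ do not depend on the choice of $F$.
They satisfy $t_{vw}t_{wv}=1$ and
\[
(x-v)G(x,v)=t_{vw}(x-w)G(x,w).
\]
Let $\Pc$ be the set of $w\in\Nc_A$ with $\int_{w-1}^{w+1}|(x-w)G(x,w)|\,dx\ge1/A$.
Since $G(w,w)=-1$, \eqref{eq:harmonic} holds for $A$ large.
If $v,w\in\Pc$ and $|v-w|\ge1$, then $\gamma\le A$ on $[w-1,w+1]$ and
\[
\int_{w-1}^{w+1}|G(x,v)|\,dx\ge\frac{|t_{vw}|}{2A|v-w|}.
\]
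There are at most $A+1$ points of $\Pc$ in $[0,1)$.
Integrating the bound of Lemma~\ref{lem:ell1} over $x\in[-1,2]$, we obtain
\[
\Eb\sum_{w\in\Pc\cap[0,1)}\ \sum_{v\in\Pc,\ |v-w|\ge1}\frac{|t_{vw}|}{|v-w|}<\infty.
\]
By stationarity, this expectation is unchanged if we restrict $v$, instead of $w$, to $[0,1)$.
So it is also finite with $t_{wv}$ in place of $t_{vw}$.
Since $|t_{vw}|+|t_{wv}|\ge2$, this contradicts~\eqref{eq:harmonic}.
\end{proof}

We can now assemble the pieces.

\begin{thm}\label{thm:main}
Let $\rho>0$.
Almost surely, the restriction of $H_\omega$ to $(\ker H_\omega)^\perp$ has simple and purely singular continuous spectrum, and every $k_x$ with $x\in\omega$ is a cyclic vector for it.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:noac} and Lemma~\ref{lem:cyclic}, it remains to exclude positive eigenvalues.
By Proposition~\ref{prop:noroots} and Fubini's theorem, for almost every $\omega$ there is a Lebesgue null Borel set $S_\omega$ with the following property.
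For positive $E\notin S_\omega$, the pair $(\omega,E)$ is regular, the boundary kernel is real and $\Nc(\omega,E)=\emptyset$.

Fix such an $\omega$.
For $x\notin\omega$ and $E>0$, let $\psi=1_{\{E\}}(H_{\omega\cup x})k_x$, so that $\nu_x(\{E\})=2\psi'(x)$.
Suppose $E\notin S_\omega$ and $\psi'(x)\ne0$.
Then $\psi(x)=\|\psi\|^2>0$ and $(H_\omega-E)\psi=-\psi(x)k_x$.
Since $E$ is not an eigenvalue of $H_\omega$,
\[
G(\cdot,x;E)=\lim_{\eta\downarrow0}(H_\omega-E-i\eta)^{-1}k_x=-\psi/\psi(x).
\]
This function is square integrable, and it gives $g(x)=-1$ and $g'(x)=-2\psi'(x)/\psi(x)\ne0$.
So $x\in\Nc(\omega,E)$, a contradiction.
On the other hand, by Lemma~\ref{lem:average}, for almost every $x$ we have $\nu_x(\{E\})=0$ for all $E\in S_\omega$ simultaneously.

Thus, for almost every $(\omega,x)$, we have $\psi'(x)=0$ for every $E>0$.
By Lemma~\ref{lem:cyclic}, $\psi$ spans the corresponding eigenspace of $H_{\omega\cup x}$.
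By~\eqref{eq:Mecke}, it follows that, almost surely, the derivative of every eigenfunction of $H_\omega$ with positive eigenvalue vanishes on all of $\omega$.
Lemma~\ref{lem:flat} shows that there are no such eigenfunctions.
\end{proof}

\section{The limit law and the singular vectors}
\label{sec:finite}

Here we return to the matrices.
Although the measures $\sigma_{\omega,0}$ are singular, their average has a positive density.

\begin{thm}\label{thm:law}
We have $\mu_\rho(\{0\})=\max(1-\rho,0)$.
On $(0,\infty)$, the measure $\mu_\rho$ is absolutely continuous, and its density satisfies $0<p(E)\le(1+\rho)/E$ almost everywhere.
Consequently, almost surely, the spectrum of $H_\omega$ is $[0,\infty)$, and $H_\omega$ is injective if and only if $\rho\ge1$.
\end{thm}
\begin{proof}
Let $s\downarrow0$ in Lemma~\ref{lem:sumrule}.
The first term tends to $\mu_\rho(\{0\})$, and the second equals $\rho\,\Eb\big(g/(1+g)\big)$, where $g=g_\omega(0;-s)$.
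If $\mu_\rho(\{0\})=0$, this forces $\rho\ge1$.
Otherwise, $\ker H_\omega\ne\{0\}$ almost surely, by ergodicity.
A nonzero element of the kernel has countably many zeros, so stationarity gives $\sigma_{\omega,0}(\{0\})>0$ almost surely.
Then $g\to\infty$ and $\mu_\rho(\{0\})=1-\rho$.

The upper bound on $p$ comes from interlacing.
Let $T(E)=\mu_\rho((E,\infty))$ and $\theta>1$.
The matrix $(\zeta_i^j)$ of size $n\times N$ is obtained from the one of size $\lfloor\theta n\rfloor\times\lfloor\theta N\rfloor$ by deleting at most $(\theta-1)(n+N)$ rows and columns in total.
Each deletion lowers the number of singular values exceeding $\sqrt{EN}$ by at most one.
Applying Proposition~\ref{prop:limit} to both matrices, we get, when $E$ and $E/\theta$ are points of continuity of $T$,
\[
T(E/\theta)\le\theta\,T(E/\theta)\le T(E)+(\theta-1)(1+\rho).
\]
So $T$ is locally Lipschitz on $(0,\infty)$, and $-E\,T'(E)\le1+\rho$.

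For positivity, suppose $\mu_\rho(S)=0$ for a set $S\subset(0,\infty)$ of positive Lebesgue measure.
Then $1_S(H_\omega)=0$ almost surely, so $\nu_x$ vanishes on the subsets of $S$ for almost every $(\omega,x)$.
By Lemma~\ref{lem:average}, $\xi_a=\xi_b$ almost everywhere on $S$, for all rational $a,b$.
Hence there is a typical $E\in S$ such that, almost surely, $1+g(\cdot;E)$ does not change sign.
By ergodicity, this sign is deterministic, and by~\eqref{eq:Mecke} it is the same after inserting finitely many points at almost any positions.
It is not negative, since $1+g_{\omega\cup u}(u)=2-(1+g(u))^{-1}$.

So the sign is positive.
By~\eqref{eq:rankone}, the ratios of consecutive leading principal minors of the matrix $I+(G(u_i,u_j))_{i,j}$ are the numbers $1+g_{\omega\cup\{u_1,\ldots,u_{j-1}\}}(u_j)$.
Thus this matrix is nonnegative for almost all, and hence all, $u_1,\ldots,u_m$.
Repeating each point $l$ times and letting $l\to\infty$, we see that $G(\cdot,\cdot;E)$ is almost surely a nonnegative definite kernel.

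Take a real Schwartz function $f\in\Hc$ of norm $1$.
With positive probability $q_\omega(f)<E$, because $\omega$ may avoid any given bounded interval.
The rapidly decaying measure $\tau=\sum_{x\in\omega}f(x)\delta_x-Ef(x)\,dx$ satisfies $(H_\omega-E)f=\int k_y\,d\tau(y)$.
By Lemma~\ref{lem:boundary} and dominated convergence,
\begin{align*}
\iint G(x,y;E)\,d\tau(x)\,d\tau(y)
&=\lim_{\eta\downarrow0}\big\langle(H_\omega-E-i\eta)^{-1}(H_\omega-E)f,(H_\omega-E)f\big\rangle\\
&=q_\omega(f)-E.
\end{align*}
This is negative with positive probability, a contradiction.
The last assertions of the theorem follow by ergodicity.
\end{proof}

Let $r=\min(n,N)$, which is almost surely the rank of $X_N$.
Let $u_1,\ldots,u_r\in\Cpx^n$ be orthonormal eigenvectors of $X_NX_N^*$ with positive eigenvalues $\lambda_1,\ldots,\lambda_r$.
The coordinates of these left singular vectors are indexed by the nodes.

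\begin{thm}\label{thm:vectors}
For every $\rho>0$,
\[
\lim_{N\to\infty}\Eb\,\frac1r\sum_{k=1}^r\Big(\|u_k\|_\infty+\frac{\|u_k\|_1}{\sqrt n}\Big)=0.
\]
\end{thm}
\begin{proof}
For probability measures $\sigma$ and $\mu$ on $[0,\infty)$, let
\[
\Psi_1(\sigma)=(\sigma\otimes\sigma)(\{\lambda=\lambda'\}),\qquad
\Psi_2(\sigma,\mu)=\inf_\varphi\Big(\int\varphi\,d\sigma\int\varphi^{-1}d\mu\Big)^{1/2},
\]
where $\varphi$ runs over the positive continuous functions that are bounded away from $0$ and $\infty$.
Both functionals are upper semicontinuous and bounded by $1$.
The first vanishes if $\sigma$ has no atoms, and the second if $\sigma$ and $\mu$ are mutually singular.

By Theorem~\ref{thm:main}, \eqref{eq:Mecke} and stationarity, $\sigma_{\omega\cup0,0}$ is almost surely singular and has no atoms.
By Theorem~\ref{thm:law}, it is then singular with respect to $\mu_\rho$.
Proposition~\ref{prop:limit} now gives
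\[
\Eb\Psi_1(\sigma_i^{(N)})\to0,\qquad\Eb\Psi_2(\sigma_i^{(N)},\mu^{(N)})\to0,
\]
and these expectations do not depend on $i$.
We have $\sigma^{(N)}_i=\sum_k\lambda_k|u_k(i)|^2\delta_{\lambda_k}$.
Thus, using the Cauchy--Schwarz inequality for the second estimate,
\[
\sum_k\lambda_k^2|u_k(i)|^4\le\Psi_1(\sigma_i^{(N)}),\qquad
\frac1{\sqrt N}\sum_k\sqrt{\lambda_k}\,|u_k(i)|\le\Psi_2(\sigma_i^{(N)},\mu^{(N)}).
\]
Averaging over $i$ and using $\|u_k\|_\infty\le\|u_k\|_4$, we see that, for each $\eps>0$, the terms with $\lambda_k>\eps$ contribute $o(1)$ to the expectation in the statement.
The remaining terms are each at most $2$.
Their expected number is at most
\[
N\big(\mu_\rho([0,\eps])-\max(1-\rho,0)+o(1)\big)=N\big(\mu_\rho((0,\eps])+o(1)\big),
\]
by Theorem~\ref{thm:law}.
Letting $\eps\to0$ finishes the proof.
\end{proof}

To interpret this, let $u$ be a unit vector with $\|u\|_\infty\le\eps$ and $\|u\|_1\le\eps\sqrt n$.
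Any $1/\eps$ of its coordinates carry at most $\eps$ of its squared norm.
Yet the coordinates of modulus greater than $n^{-1/2}$, of which there are at most $\eps n$, carry all but $\eps$ of it.

The numerical results of~\cite{BG} for Toeplitz matrices suggest a quantitative form of Theorem~\ref{thm:vectors}, which we have not been able to prove.

\begin{ques}
Is there $c>0$ such that all but $o(N)$ of the vectors $u_k$ satisfy $\|u_k\|_\infty\le N^{-c}$ and $\|u_k\|_1\le N^{1/2-c}$?
\end{ques}

\end{document}
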